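\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,tcolorbox}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exmp}[theo]{Example}
\newtheorem{ques}[theo]{Question}
\newtheorem{remk}[theo]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Const}{\mathfrak{C}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\si}{\mathsf{si}}
\newcommand{\m}{\mathbf{m}}
\renewcommand{\epsilon}{\varepsilon}

\title{Measurable Local Lemma: unbounded degrees and Shearer's criterion}
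\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The general form of the Lov\'asz Local Lemma (LLL) allows constraints with different probabilities and with arbitrarily many neighbors. Its known measurable counterparts for arbitrary Borel problems require a uniform bound on the dependency degree. We remove this requirement. Consider a Borel constraint satisfaction problem with a locally finite dependency graph and violation probabilities $p$. Suppose that, for some $\epsilon>0$, the numbers $(1+\epsilon)p^{1-\epsilon}$ satisfy the general LLL condition, or just Shearer's optimal criterion. We show that the problem has a measurable solution with respect to any given Borel probability measure, as well as a Baire measurable solution. When the asymptotic separation index is finite, it has a Borel solution. The random variables may be continuous. The measurable statement fails if $\epsilon=0$ or if local finiteness is dropped.
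\end{abstract}

\maketitle

\section{Introduction}

Descriptive combinatorics asks which combinatorial constructions can be carried out with Borel, measurable, or Baire measurable functions; see \cite{KM} for a survey and \cite{Kechris} for background. One of its few general tools is the \emph{Lov\'asz Local Lemma} (the \emph{LLL}) \cite{EL}. Bernshteyn and Yu \cite{BY} recently showed that the Borel LLL of Cs\'oka, Grabowski, M\'ath\'e, Pikhurko, and Tyros \cite{CGMPT} needs neither a finite set of labels nor a bound on the sizes of the constraints. One finiteness assumption remains in that work and in the known measurable versions for arbitrary Borel problems: a uniform bound on the number of neighbors of a constraint. The classical LLL needs no such bound. Our aim is to show that the measurable LLL does not need it either.

We follow the formalism of \cite{BY}.

\begin{defn}[Constraint satisfaction problems]
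A \textbf{CSP} $\Pi=(V,\Lambda,\Const,\dom,\Bad)$ consists of sets $V$ of \textbf{variables}, $\Lambda$ of \textbf{labels}, and $\Const$ of \textbf{constraints}, together with a finite set $\dom(c)\subseteq V$ and a set $\Bad(c)\subseteq\Lambda^{\dom(c)}$ for each $c\in\Const$. A function $f\colon V\to\Lambda$ \textbf{violates} $c$ if $f|_{\dom(c)}\in\Bad(c)$, and it is a \textbf{solution} if it violates no constraint. In the \textbf{dependency graph} $D_\Pi$, two distinct constraints are adjacent when their domains meet. We write $N(c)$ and $N[c]$ for the open and closed neighborhoods of $c$ in $D_\Pi$.
\end{defn}

Throughout, $(\Lambda,\P)$ is a standard probability space, the sets $\Bad(c)$ are Borel, and $p_\Pi(c)$ is the product measure of $\Bad(c)$. For finite $\Const$, the \emph{general LLL} \cite[Lem.~5.1.1]{AS} provides a solution whenever $q=p_\Pi$ satisfies
\begin{equation}\label{eq:LLL}
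q(c)\,\le\, x(c)\prod_{c'\in N(c)}(1-x(c'))\quad\text{for all }c\in\Const,\text{ for some }x\colon\Const\to[0,1).
\end{equation}
Shearer \cite{Shearer} found the optimal condition of this kind.

\begin{defn}[Shearer's criterion]
For $q\colon\Const\to[0,\infty)$ and finite $S\subseteq\Const$, let
\[
Z_S(q)\,:=\,\sum_{I\subseteq S\text{ independent in }D_\Pi}\ \prod_{c\in I}(-q(c)).
\]
We call $q$ \textbf{admissible on} $A\subseteq\Const$ if $Z_S(q)>0$ for all finite $S\subseteq A$, and \textbf{admissible} if it is admissible on $\Const$.
\end{defn}

Condition \eqref{eq:LLL} implies admissibility. Shearer proved that a finite family of events whose probabilities are admissible can be avoided, and that for abstract probability spaces no weaker condition on the probabilities and the dependency graph suffices.

Now let $\Pi$ be a \emph{Borel} CSP (see \S\ref{subsec:prelim}). It need not have a Borel solution even if $p_\Pi$ is tiny: Thornton \cite{Thornton}, using the method of Marks \cite{Marks}, gave counterexamples with maximum degree $d$ and $p_\Pi=2^{-d}$. So it is natural to allow an exceptional null or meager set.

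\begin{ques}\label{ques:main}
If a Borel CSP satisfies the general LLL condition, or Shearer's criterion, must it have a measurable solution? A Baire measurable one?
\end{ques}

Bernshteyn \cite{Ber19} showed that all but an arbitrarily small measure of the constraints can be satisfied, and that invariant problems over Bernoulli shifts have exact measurable solutions (see also Kun \cite{Kun}). He also showed that the answer is negative in general, by examples in which each variable lies in infinitely many constraints. The following exact results apply beyond Bernoulli shifts. In all of them $p_\Pi\le p$ and $D_\Pi$ has maximum degree at most $d<\infty$.
\begin{itemize}
\item If $p(d+1)^8\le 2^{-15}$, $\Lambda$ is finite, and the domains have bounded size, then there are measurable and Baire measurable solutions (Bernshteyn \cite{Ber23}).
\item If $p(e(d+1))^{s+1}\le 1$, $\Lambda$ is finite, and the separation index (defined below) is at most $s$, then there is a Borel solution. The case $s=1$ yields Baire measurable solutions (Bernshteyn and Weilacher \cite{BW}).
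\item If $p(e(d+1))^{s}<1$ and the exponential growth rate of $D_\Pi$ is less than $s$, then there is a Borel solution (Bernshteyn and Yu \cite{BY}, extending \cite{CGMPT}).
\end{itemize}

Our main result answers Question~\ref{ques:main} for all locally finite dependency graphs, up to an arbitrarily small slack.

\begin{tcolorbox}
\begin{theo}\label{theo:main}
Let $\Pi$ be a Borel CSP with $D_\Pi$ locally finite. Suppose that
\begin{equation}\label{eq:hyp}
(1+\epsilon)\,p_\Pi^{\,1-\epsilon}\ \text{ is admissible for some }\epsilon\in(0,1).
\end{equation}
\begin{enumerate}
\item For every Borel probability measure $\mu$ on $V$, $\Pi$ has a $\mu$-measurable solution.
\item For every compatible Polish topology on $V$, $\Pi$ has a Baire measurable solution.
\end{enumerate}
\end{theo}
\end{tcolorbox}

The measure $\mu$ need not be invariant, and nothing is assumed about growth, amenability, the label set, or the sizes of the domains. The hypothesis covers the familiar forms of the LLL as follows.

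\begin{corl}\label{corl:forms}
Both conclusions of Theorem~\ref{theo:main} hold for a Borel CSP $\Pi$ in each of these cases:
\begin{enumerate}
\item $D_\Pi$ is locally finite and $q=(1+\epsilon)p_\Pi^{1-\epsilon}$ satisfies \eqref{eq:LLL} for some $\epsilon\in(0,1)$;
\item $D_\Pi$ has finite maximum degree and $\lambda p_\Pi$ is admissible for some $\lambda>1$;
\item $D_\Pi$ has maximum degree at most $d$, where $d\ge2$, and $p_\Pi\le p<(d-1)^{d-1}/d^d$. This holds in particular if $e\,p\,(d+1)\le1$.
\end{enumerate}
\end{corl}

\begin{exmp}[Non-uniform hypergraphs]
For each $\delta\in(0,1)$ there is $k$ with the following property. Let $H$ be a Borel hypergraph with finite edges, all of size at least $k$. Suppose each vertex lies in finitely many edges, and in at most $2^{(1-\delta)j}$ edges of size $j$ for every $j$. Then $H$ has measurable and Baire measurable $2$-colorings with no monochromatic edge. Indeed, put $x(c):=2^{-(1-\delta/2)|c|}$ for each edge $c$. For large $k$ the product in \eqref{eq:LLL} is at least $2^{-\delta|c|/8}$, and Corollary~\ref{corl:forms}(i) applies with $\epsilon=\delta/8$.
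\end{exmp}

Part (ii) of Theorem~\ref{theo:main} comes from a Borel statement. Let $G_\Pi$ be the graph on $V$ joining distinct variables that lie in a common domain, and let $G_\Pi^r$ join distinct variables at distance at most $r$ in $G_\Pi$. The \textbf{separation index} $\si(G)$ of a Borel graph $G$ is the least $s$ such that its vertices can be partitioned into $s+1$ Borel sets, each inducing a subgraph with finite components. The \textbf{asymptotic separation index} of $G$ is $\sup_r\si(G^r)$ \cite{CJMST}.

\begin{tcolorbox}
\begin{theo}\label{theo:Borel}
Let $\Pi$ be a Borel CSP with $D_\Pi$ locally finite, and let $R\ge1$ and $s\ge0$ be integers with $\si(G_\Pi^{2R+1})\le s$. If $p_\Pi^{\,\alpha}$ is admissible for $\alpha=(1+1/R)^{-s}$, then $\Pi$ has a Borel solution.

In particular, \eqref{eq:hyp} implies that there is a Borel solution whenever $\liminf_{r\to\infty}\si(G_\Pi^r)/r=0$, for instance when $G_\Pi$ has finite asymptotic separation index.
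\end{theo}
\end{tcolorbox}

Part (i) cannot be obtained this way, since $\si(G^r)$ grows exponentially when $G$ is not $\mu$-hyperfinite \cite[Thm.~E]{GMRS}. Its proof takes up most of the paper. The next two examples show that neither hypothesis can be omitted from it.

\begin{exmp}[Slack is needed]
Let $\theta$ be irrational and join each $t\in\R/\Z$ to $-t$ and $\theta-t$. After countably many components are discarded, this standard graph is a union of lines. Orienting its edges with no sinks is a CSP with $p_\Pi=1/4$, which is admissible on a line. A measurable solution would have no sources almost everywhere, since a line has at most one source. The set $A$ of points $t$ whose outgoing edge leads to $-t$ would then be invariant under rotation by $\theta$, and $-A$ would be its complement. This contradicts ergodicity.
\end{exmp}

\begin{exmp}[Local finiteness is needed]
This is a simple instance of the phenomenon found in \cite{Ber19}. Let $V=\R/\Z$ and let $\Lambda$ be a large finite set with the uniform measure. For $t\in V$ and $n\ge1$, let the constraint $(t,n)$ be violated when $f(t+i4^{-n})=f(t+(i+1)4^{-n})$ for at least $n/2$ indices $0\le i<n$. Its probability is at most $2^n|\Lambda|^{-n/2}$. With $x(t,n):=2^{-n}$, the product in \eqref{eq:LLL} is at least $e^{-12n}$, so \eqref{eq:hyp} holds with $\epsilon=1/2$. For a Lebesgue measurable solution, the set $\{t: f(t)=f(t+4^{-n})\}$ would have measure at most $1/2$ for all $n$, whereas its measure tends to $1$.
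\end{exmp}

\begin{remk}
For bounded degree, the slack in the exponent in \eqref{eq:hyp} costs nothing, by Corollary~\ref{corl:forms}(ii). For unbounded degree it is a real assumption, of the kind used for derandomization in \cite{CGH}. We do not know whether a multiplicative slack alone suffices in that case, so this form of Question~\ref{ques:main} remains open.
\end{remk}

Our proof uses neither the Moser--Tardos Algorithm nor distributed algorithms. We label the variables gradually while keeping the conditional probabilities of the constraints admissible. A single variable can always be labeled so as to preserve Shearer's criterion; this idea underlies the rounding algorithm of Harvey, Srivastava, and Vondr\'ak \cite{HSV}. The difficulty is that we must label infinitely many variables at once, and admissibility is a global condition.

We overcome this in two steps. First, up to a small loss in the exponent, admissibility can be checked on balls of a fixed radius, whatever the degrees (\S\ref{subsec:local}). This already gives Theorem~\ref{theo:Borel}, by the class-by-class scheme of \cite{BW}. Second, we construct a random process that labels each variable with probability close to $1$ and \emph{never} destroys admissibility on small sets (\S\ref{subsec:most}). It is guided by truncations of the cluster expansion of $\log Z$, which are supermartingales for a suitably biased choice of labels (\S\ref{subsec:one}). Skipping variables in dangerous places goes back to Beck \cite{Beck}. Derandomizing through a Borel coloring and iterating partial solutions are as in \cite{Ber23}. The facts in \S\ref{subsec:rec} and Lemma~\ref{lemma:series} are essentially known \cite{Shearer,SS,Weitz}, and we include their short proofs.

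\section{Shearer's criterion and its local analysis}\label{sec:Shearer}

In this section we fix a CSP $\Pi$ whose dependency graph $D:=D_\Pi$ is locally finite. We write $B(c,r)$ for the closed ball of radius $r$ around $c$ in $D$. A \textbf{weight function} is a map $q\colon\Const\to[0,\infty)$.

\subsection{The ratio recursion}\label{subsec:rec}

Fix a linear order on $\Const$. A \textbf{state} is a pair $\sigma=(S,c)$ with $S\subseteq\Const$ finite and $c\in S$. If $c_1<\dots<c_k$ are the neighbors of $c$ in $S$, then the \textbf{children} of $\sigma$ are the states $(S\setminus\{c,c_1,\dots,c_{i-1}\},\,c_i)$ for $1\le i\le k$. We write $\tau\prec\sigma$ if $\tau$ is a child of $\sigma$. Since $Z_S=Z_{S\setminus\{c\}}-q(c)Z_{S\setminus N[c]}$, the ratios
\[
r_q(S,c)\,:=\,1-\frac{Z_S(q)}{Z_{S\setminus\{c\}}(q)}\,=\,q(c)\,\frac{Z_{S\setminus N[c]}(q)}{Z_{S\setminus\{c\}}(q)}
\]
satisfy, by telescoping,
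\begin{equation}\label{eq:rec}
r_q(\sigma)\,=\,q(c)\prod_{\tau\prec\sigma}(1-r_q(\tau))^{-1}
\end{equation}
whenever $Z_{S'}(q)>0$ for all $S'\subsetneq S$. In particular, if $q$ is admissible on $S$, then $q(c)\le r_q(S,c)<1$.

\begin{lemma}\label{lemma:super}
Let $A\subseteq\Const$. Suppose $\bar r$ assigns a number in $[0,1)$ to each state $\sigma=(S,c)$ with $S\subseteq A$, and $\bar r(\sigma)\ge q(c)\prod_{\tau\prec\sigma}(1-\bar r(\tau))^{-1}$ for all such states. Then $q$ is admissible on $A$.
\end{lemma}

\begin{proof}
Induction on $|S|$, using \eqref{eq:rec}, gives $r_q(S,c)\le\bar r(S,c)<1$ and hence $Z_S(q)>0$.
\end{proof}

Taking $\bar r=r_q$ shows that admissibility on $A$ is preserved when the weights decrease. Taking $\bar r(S,c)=x(c)$ shows that \eqref{eq:LLL} implies admissibility. Neither fact uses local finiteness.

\begin{proof}[Proof of Corollary~\ref{corl:forms} from Theorem~\ref{theo:main}]
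Case (i) is now clear. For (ii), let $d$ bound the degrees and let $r$ be the ratios of the admissible function $\kappa^4p_\Pi$, where $\kappa>1$. Put $\bar r:=\kappa^{-2}r+\zeta$. If $\zeta>0$ is small enough in terms of $\kappa$ and $d$, then $\bar r<1$ and
\[
\prod_{\tau\prec\sigma}(1-\bar r(\tau))^{-1}\,\le\,\kappa\,\min\Big\{\prod_{\tau\prec\sigma}(1-r(\tau))^{-1},\ (1-\kappa^{-2})^{-d}\Big\}.
\]
By Lemma~\ref{lemma:super}, $\kappa p_\Pi+\zeta'$ is admissible for $\zeta':=\zeta\kappa^{-1}(1-\kappa^{-2})^d$. For small $\epsilon$ we have $(1+\epsilon)t^{1-\epsilon}\le\kappa t+\zeta'$ on $[0,1]$, which gives \eqref{eq:hyp}. Case (iii) follows from (ii), since every constant less than $(d-1)^{d-1}/d^d$ is admissible \cite{Shearer}.
\end{proof}

\subsection{Admissibility is local}\label{subsec:local}

\begin{lemma}\label{lemma:local}
Let $R\ge1$. If $q$ is admissible on every ball of radius $R$ in $D$, then $q^{1+1/R}$ is admissible.
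\end{lemma}

\begin{proof}
For every state $\sigma=(S,c)$ and $0\le n<R$, define
\[
r_0(\sigma):=q(c),\qquad r_{n+1}(\sigma):=q(c)\prod_{\tau\prec\sigma}(1-r_n(\tau))^{-1}.
\]
We claim that $r_n(S,c)\le r_q(S\cap A,c)<1$ whenever $A\supseteq B(c,n)$ and $q$ is admissible on $A$. This is clear for $n=0$. If $A\supseteq B(c,n+1)$, then the children of $(S\cap A,c)$ are obtained from those of $(S,c)$ by intersecting with $A$, so the claim follows by induction from \eqref{eq:rec}. Thus $r_0,\dots,r_R$ are well defined and take values in $[0,1)$.

Let $\bar r:=\prod_{n=0}^{R-1}r_n^{1/R}$. By the inequality of arithmetic and geometric means, $\bar r+\prod_{n=0}^{R-1}(1-r_n)^{1/R}\le1$. Hence
\[
q(c)^{1+1/R}\prod_{\tau\prec\sigma}(1-\bar r(\tau))^{-1}\,\le\,r_0(\sigma)^{1/R}\prod_{n=0}^{R-1}r_{n+1}(\sigma)^{1/R}\,=\,\bar r(\sigma)\,r_R(\sigma)^{1/R}\,\le\,\bar r(\sigma),
\]
and Lemma~\ref{lemma:super} applies.
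\end{proof}

\subsection{The cluster expansion}\label{subsec:series}

Introduce an indeterminate $z_c$ for each $c\in\Const$. For any $A\subseteq\Const$, let $Z_A$ be the formal power series $\sum_I\prod_{c\in I}(-z_c)$, summed over the finite independent sets $I\subseteq A$, and let $Z:=Z_\Const$. Monomials are written $z^\m$, where $\m=(m_c)_{c\in\Const}$ has finite support, and $|\m|:=\sum_cm_c$ is the degree. Define $a_\m$ and $P_c$ by
\[
-\log Z=\sum_\m a_\m z^\m,\qquad P_c\,:=\,z_c\frac{\partial}{\partial z_c}(-\log Z)\,=\,\frac{z_cZ_{\Const\setminus N[c]}}{Z}\,=\,\sum_\m m_c\,a_\m z^\m.
\]

\begin{lemma}\label{lemma:series}
\begin{enumerate}
\item For $A'\subseteq A$, the series $Z_{A'}/Z_A$ has nonnegative coefficients. If $A$ is finite and $q$ is admissible on $A$, then it converges at $q$ to $Z_{A'}(q)/Z_A(q)$.
\item We have $a_\m\ge0$, and $a_\m=0$ unless the support of $\m$ is connected in $D$.
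\item If $\gamma>0$ and $e^\gamma q$ is admissible, then $P_c(q)\le1/\gamma$ for all $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The coefficient of $z^\m$ is unchanged when the indeterminates outside its support are set to $0$, so we may assume $A$ is finite. By induction and \eqref{eq:rec}, each ratio $r(S,c)$ with $S\subseteq A$ is a series with nonnegative coefficients and no constant term. If $q$ is admissible on $A$, it converges at $q$ to $r_q(S,c)<1$. The series $Z_{A'}/Z_A$ is a product of factors $(1-r(S,c))^{-1}$.

(ii) By (i), each $P_c$ has nonnegative coefficients. If there are no edges between disjoint sets $S$ and $S'$, then $\log Z_{S\cup S'}=\log Z_S+\log Z_{S'}$.

(iii) For finite $S\ni c$, the terms of $P_c(q)$ supported in $S$ add up to $r/(1-r)$, where $r=r_q(S,c)\le e^{-\gamma}r_{e^\gamma q}(S,c)<e^{-\gamma}$. This is at most $1/(e^\gamma-1)\le1/\gamma$.
\end{proof}

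Conversely, a failure of admissibility on a small set is visible in the terms of low degree.

\begin{lemma}\label{lemma:detect}
Let $\gamma>0$, $n\ge1$, and let $A\subseteq\Const$ have at most $w$ elements. If $e^{-\gamma}q$ is not admissible on $A$, then the terms of $\sum_{c\in A}P_c(q)$ of degree at most $4^wn$ add up to at least $e^{\gamma n}$.
\end{lemma}

\begin{proof}
Choose $S\subseteq A$ with $Z_S(e^{-\gamma}q)\le0$. The polynomial $Z_S(tq)$ has degree at most $w$ in $t$, equals $1$ at $t=0$, and has a root in $(0,e^{-\gamma}]$. So $Z_S(tq)=\prod_j(1-\zeta_jt)$ with at most $w$ nonzero complex numbers $\zeta_j$, one of which is real and at least $e^\gamma$. Apply $-t\frac{d}{dt}\log$ to this identity. It shows that, for each $k\ge1$, the terms of $\sum_{c\in S}P_c(q)$ of degree $k$ supported in $S$ add up to $\sum_j\zeta_j^k$.

Among the exponents $0,n,2n,\dots,4^wn$ there are two for which, for every $j$, the corresponding powers of $\zeta_j$ lie in the same half-open quadrant. Their difference $k$ satisfies $n\le k\le4^wn$ and $\operatorname{Re}\zeta_j^k\ge0$ for all $j$. Hence $\sum_j\zeta_j^k\ge e^{\gamma n}$.
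\end{proof}

Let $C$ be a clique in $D$. An independent set meets $C$ at most once, so
\begin{equation}\label{eq:Y}
Z=Z_{\Const\setminus C}\,(1-Y),\qquad\text{where}\qquad Y:=\sum_{b\in C}z_b\,\frac{Z_{\Const\setminus N[b]}}{Z_{\Const\setminus C}}.
\end{equation}
The series $Y$ has nonnegative coefficients and is \textbf{$C$-linear}, meaning that each of its monomials has total degree exactly $1$ in $(z_b)_{b\in C}$. Taking logarithmic derivatives in \eqref{eq:Y} gives
\begin{equation}\label{eq:clique}
\sum_{b\in C}P_b=\frac{Y}{1-Y},\qquad\qquad\big(\text{the terms of $P_c$ that involve $C$}\big)=\frac{Y_c}{1-Y},
\end{equation}
where $Y_c:=z_c\,\partial Y/\partial z_c$ is again $C$-linear with nonnegative coefficients. By the first identity and Lemma~\ref{lemma:series}(ii), every monomial of $Y$ has connected support.

\subsection{Labeling one variable}\label{subsec:one}

A \textbf{partial labeling} is a function $f\colon U\to\Lambda$ with $U\subseteq V$. Let $p_f(c)$ be the probability that $c$ is violated when $f$ is extended by independent $\P$-random labels. The graph $D$ stays fixed as variables get labeled. Note that if $\dom(c)\subseteq U$ and $p_f(c)<1$, then $f$ does not violate $c$.

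For a variable $v$, the set $C_v:=\{c:v\in\dom(c)\}$ is a clique. If $v\notin U$ and $f_a$ extends $f$ by $v\mapsto a$, then $p_{f_a}=p_f$ outside $C_v$. By Fubini's theorem and Jensen's inequality,
\begin{equation}\label{eq:Jensen}
\int p_{f_a}(c)^\alpha\,d\P(a)\,\le\,p_f(c)^\alpha\qquad\text{for }0<\alpha\le1.
\end{equation}

\begin{lemma}\label{lemma:finite}
Let $0<\alpha\le1$, let $S\subseteq\Const$ be finite, and suppose $p_f^\alpha$ is admissible on $S$. Let $F$ be a finite set of variables not labeled by $f$. Then the set of $\phi\in\Lambda^F$ such that $p_{f\cup\phi}^\alpha$ is admissible on $S$ has positive measure.
\end{lemma}

\begin{proof}
By induction and Fubini's theorem, we may assume $F=\{v\}$. Let $C:=C_v$, $q:=p_f^\alpha$, and $q_a:=p_{f_a}^\alpha$. For $S'\subseteq S$, let $Y_{S'}$ consist of the terms of $Y$ supported in $S'$. By \eqref{eq:Y} and Lemma~\ref{lemma:series}(i),
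\[
Z_{S'}(q_a)\,=\,Z_{S'\setminus C}(q)\,(1-Y_{S'}(q_a))\,\ge\,Z_{S'\setminus C}(q)\,(1-Y_S(q_a)).
\]
Since $Y$ is $C$-linear, \eqref{eq:Jensen} gives $\int Y_S(q_a)\,d\P(a)\le Y_S(q)<1$. So $Y_S(q_a)<1$ on a set of positive measure.
\end{proof}

Formula \eqref{eq:clique} suggests a better choice of label. If $a$ is drawn with density proportional to the positive part of $1-Y(q_a)$, then the denominator in \eqref{eq:clique} cancels, and formally no $P_c$ increases in expectation. We need a finite-range version of this observation. Truncating $P_c$ by degree does not work, because the cancellation mixes terms of different degrees. Instead we give the constraints \emph{lengths}, truncate by length, and lengthen the constraints in $C_v$ when $v$ is labeled.

For the rest of this section, suppose that $D$ has maximum degree at most $d$. Fix $\eta\in(0,1/2)$ and positive integers $L$ and $M$, and set
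\begin{equation}\label{eq:constants}
J:=\lceil2/\eta\rceil,\qquad K:=\frac{32(d+1)}{\eta^2},\qquad\beta:=\frac{\eta}{2K^2M(L+1)}.
\end{equation}
Given $\ell\colon\Const\to[1,\infty)$, the \textbf{$\ell$-length} of $z^\m$ is $\ell(\m):=\sum_cm_c\ell(c)$. Define
\[
S_c(q,\ell):=\sum_{\ell(\m)\le M}m_c\,a_\m q^\m,\qquad S^+_c(q,\ell):=\sum_{\ell(\m)\le M,\ |\m|>L}m_c\,a_\m q^\m.
\]
These are finite sums, and they depend only on the restrictions of $q$ and $\ell$ to $B(c,M)$.

\begin{lemma}\label{lemma:step}
Let $C$ be a nonempty clique. Let $q$ and $q_a$, $a\in\Lambda$, be weight functions, Borel in $a$, such that $q_a=q$ outside $C$ and $\int q_a(b)\,d\P(a)\le(1-\eta)q(b)$ for $b\in C$. Let $\ell'$ be obtained from $\ell$ by adding $\Delta$ to its values on $C$. Suppose that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M\ge L(L+1)\sup\ell$;
\item $\Delta\ge JL\,\ell(c)$ for every $c$ within distance $L$ of $C$;
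\item $\sum_{b\in C}S^+_b(q,\ell)\le\eta/8$.
\end{enumerate}
Let $Y^*$ consist of the terms of $Y$ of $\ell$-length at most $M$, and put
\[
E:=\big\{a\in\Lambda:\ Y^*(q_a)\le1-\eta/4\ \text{ and }\ q_a(b)\le\tfrac{\eta K}{4}\,q(b)\text{ for all }b\in C\big\}.
\]
Then $\P(E)>0$. Let $\nu$ be the probability measure on $E$ with $\P$-density proportional to $1-Y^*(q_a)$. For every $c\in\Const$, the increment $\xi_c(a):=S_c(q_a,\ell')-S_c(q,\ell)$ satisfies
\[
|\xi_c|\le KM(L+1)\ \text{ on }E,\qquad\int\xi_c\,d\nu\le0,\qquad\int e^{\beta\xi_c}\,d\nu\le1.
\]
\end{lemma}

\begin{proof}
Call a term of $Y$ \emph{short} if its degree is at most $L$, and let $y$ be the sum of the short terms evaluated at $q$. By \eqref{eq:clique}, the sum in (c) collects the terms of $Y+Y^2+\cdots$ of degree greater than $L$ and $\ell$-length at most $M$. These include the terms of $Y^*$ that are not short. By (a), they also include all products of $L+1$ short terms, so $y^{L+1}\le\eta/8$. Therefore
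\begin{equation}\label{eq:y}
y<1,\qquad Y^*(q)\le y+\eta/8,\qquad\sum_{b\in C}S_b(q,\ell)\le y+y^2+\dots+y^L+\eta/8\le L+1.
\end{equation}

Since $|C|\le d+1$, Markov's inequality shows that the second condition defining $E$ fails with probability at most $4(d+1)/(\eta K)=\eta/8$. Where the first condition fails, $1-Y^*(q_a)<\eta/4$. Also $\int Y^*(q_a)\,d\P\le(1-\eta)Y^*(q)$, as $Y^*$ is $C$-linear. Hence
\[
I:=\int_E(1-Y^*(q_a))\,d\P\ \ge\ 1-(1-\eta)\Big(y+\frac\eta8\Big)-\frac\eta4-\frac\eta8\ \ge\ \Big(1-\frac\eta2\Big)(1-y)+\frac{\eta y}2\ >\ 0.
\]
Thus $\P(E)>0$. Since $y<1$ and $\eta J/2\ge1$, we also get
\begin{equation}\label{eq:I}
I\,(1+y+\dots+y^{J-1})\ \ge\ \Big(1-\frac\eta2\Big)(1-y^J)+\frac{\eta J}{2}\,y^J\ \ge\ 1-\frac\eta2.
\end{equation}

Now fix $c$. Let $X$ and $X_a$ be the contributions of the monomials involving $C$ to $S_c(q,\ell)$ and $S_c(q_a,\ell')$ respectively. The other contributions coincide, so $\xi_c(a)=X_a-X$. Let $H$ consist of the terms of $Y_c$ of $\ell'$-length at most $M$. We claim that, for $a\in E$,
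\begin{equation}\label{eq:sandwich}
X_a\,\le\,\frac{H(q_a)}{1-Y^*(q_a)}\qquad\text{and}\qquad X\,\ge\,H(q)\,(1+y+\dots+y^{J-1}).
\end{equation}
By \eqref{eq:clique}, $X$ and $X_a$ are sums of products of one term of $Y_c$ and some terms of $Y$. If such a product has $\ell'$-length at most $M$, then so do all its factors. As $\ell\le\ell'$, this gives the first inequality. For the second, each term of $H$ involves $C$ and so has $\ell$-length at most $M-\Delta$. A short term is supported within distance $L$ of $C$, so by (b) a product of fewer than $J$ short terms has $\ell$-length at most $\Delta$. Hence every product appearing on the right-hand side is counted in $X$.

Since $H$ is $C$-linear, \eqref{eq:I} and \eqref{eq:sandwich} yield
\[
\int X_a\,d\nu\ \le\ \frac1I\int H(q_a)\,d\P\ \le\ \frac{(1-\eta)H(q)}{I}\ \le\ \frac{1-\eta}{1-\eta/2}\,X\ \le\ \Big(1-\frac\eta2\Big)X.
\]
On $E$ we have $X_a\le\frac{\eta K}{4}H(q)\cdot\frac4\eta\le KX$. Thus $\int\xi_c\,d\nu\le-\eta X/2$ and $|\xi_c|\le KX$. Moreover, each monomial $z^\m$ counted in $X$ has $m_c\le M\le M\sum_{b\in C}m_b$. So $X\le M\sum_{b\in C}S_b(q,\ell)\le M(L+1)$ by \eqref{eq:y}. This proves the first two assertions. Finally, $|\beta\xi_c|\le1$, and $e^t\le1+t+t^2$ for $|t|\le1$, so
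\[
\int e^{\beta\xi_c}\,d\nu\ \le\ 1-\frac{\beta\eta X}{2}+\beta^2K^2M(L+1)\,X\ =\ 1.\qedhere
\]
\end{proof}

\section{Solving Borel CSPs}\label{sec:Borel}

\subsection{Preliminaries}\label{subsec:prelim}

As in \cite{BY}, a CSP is \textbf{Borel} if $V$, $\Lambda$, and $\Const$ are standard Borel spaces, $\dom$ is a Borel map to the space of finite subsets of $V$, and $\{(c,\phi):\phi\in\Bad(c)\}$ is Borel. If $f$ is a Borel partial labeling of a Borel CSP, then $p_f$ is Borel \cite[Thm.~17.25]{Kechris}. Quantifiers over finite neighborhoods preserve Borelness, by the Luzin--Novikov theorem \cite[Thm.~18.10]{Kechris}.

In this section $\Pi$ is Borel and $D:=D_\Pi$ is locally finite; then so is $G:=G_\Pi$. For $A\subseteq\Const$ we write $\dom(A):=\bigcup_{c\in A}\dom(c)$. Variables outside $\dom(\Const)$ can be given a fixed label, so we assume there are none.

\subsection{Proof of Theorem~\ref{theo:Borel}}

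Let $V=U_0\sqcup\dots\sqcup U_s$ be a Borel partition such that each $G^{2R+1}[U_i]$ has finite components. Let $\alpha_i:=(1+1/R)^{i-s}\le1$ for $0\le i\le s$. Suppose $f$ is a Borel labeling of $U_0\cup\dots\cup U_{i-1}$ such that $p_f^{\alpha_i}$ is admissible. For $i=0$ this is the hypothesis of the theorem.

For each component $F$ of $G^{2R+1}[U_i]$, let $S_F$ be the finite set of constraints within distance $2R$ of some constraint whose domain meets $F$. By Lemma~\ref{lemma:finite}, the labelings $\phi_F\in\Lambda^F$ for which $p_{f\cup\phi_F}^{\alpha_i}$ is admissible on $S_F$ form a set of positive measure. The components form a Borel family of finite sets, so large section uniformization \cite[Cor.~18.7]{Kechris} selects such $\phi_F$ in a Borel way. Let $f'$ be the union of $f$ and all the $\phi_F$.

Let $B$ be a ball of radius $R$ in $D$. Any two variables in $\dom(B)$ are at distance at most $2R+1$ in $G$, so $\dom(B)$ meets at most one component $F$. If it meets none, then $p_{f'}=p_f$ on $B$. Otherwise $B\subseteq S_F$ and $p_{f'}=p_{f\cup\phi_F}$ on $B$. In both cases $p_{f'}^{\alpha_i}$ is admissible on $B$.

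If $i<s$, Lemma~\ref{lemma:local} shows that $p_{f'}^{\alpha_{i+1}}$ is admissible, and we continue. If $i=s$, then $f'$ is defined everywhere and $p_{f'}<1$, so $f'$ is a solution.

For the last sentence of the theorem, $\si(G^r)$ is nondecreasing in $r$. So we can choose $R$ and $s$ with $s/R$ so small that $(1+1/R)^{-s}\ge1-\epsilon$. \qed

\begin{remk}\label{remk:exists}
Under \eqref{eq:hyp}, the restriction of $\Pi$ to each component of $G$ has a solution. Indeed, a component is countable, and alternating annuli of width $r$ around any vertex witness $\si(G^r)\le1$ on it. So Theorem~\ref{theo:Borel} applies.
\end{remk}

\subsection{Labeling most of the variables}\label{subsec:most}

The next proposition is the main step. It assumes bounded degree, but its conclusion is strong enough to let us remove that assumption in \S\ref{subsec:final}.

\begin{prop}\label{prop:most}
Suppose $D$ has maximum degree at most $d$ and $|\dom(c)|\le d$ for all $c$. Let $0<\alpha\le1$ and $0<\lambda'<\lambda$. Let $f$ be a Borel partial labeling such that $\lambda p_f^\alpha$ is admissible, and let $W$ be a Borel set of variables not labeled by $f$. Let $w\ge1$, $\delta>0$, and let $\mu$ be a Borel measure on $W$ of total mass at most $1$.

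Then $f$ can be extended to a Borel set $W'\subseteq W$ with $\mu(W\setminus W')\le\delta$, in such a way that the extension $f'$ is Borel and $\lambda'p_{f'}^\alpha$ is admissible on every set of at most $w$ constraints.
\end{prop}

\begin{proof}
Let $\gamma:=\frac14\log(\lambda/\lambda')$. Choose $\eta\in(0,1/2)$ with $(1-\eta)^d\ge e^{-\gamma}$, and then integers $L$ and $T$ such that
\[
\frac{8(d+1)}{\eta\gamma^2L}\le\frac\delta3\qquad\text{and}\qquad\frac{(d+1)^{L+2}}{T}\le\frac\delta3.
\]
With $J$, $K$, and $\beta$ as in \eqref{eq:constants}, put $Q:=JL(d+1)$ and $\ell^*:=(d+1)Q^T$. Finally, choose $M$ so large that $M\ge L(L+1)\ell^*$, $M^3\ge1/\gamma$, the integer $n:=\lfloor M/(4^w\ell^*)\rfloor$ is positive, and
\begin{equation}\label{eq:M}
w\big(M^3+KM(L+1)\big)<e^{\gamma n},\qquad(d+1)^{M+1}e^{-\beta(M^3-1/\gamma)}\le\frac\delta3.
\end{equation}
This is possible because $n$ grows linearly and $\beta M^3$ quadratically in $M$. By \cite[Prop.~4.6]{KST}, there is a Borel coloring of $W$ with finitely many colors in which, for every $c$, the variables of $W\cap\dom(B(c,M))$ have distinct colors.

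\smallskip
\noindent\emph{The process.} For each color $i$, independently choose a uniformly random time $t_i\in(0,1]$ and an i.i.d.\ sequence of pairs $(a,u)\in\Lambda\times[0,1]$ with law $\P\times\text{Lebesgue}$. Almost surely the times are distinct, and we consider only such outcomes. The \textbf{slot} of a time $t\in(0,1]$ is $\lceil Tt\rceil\in\{1,\dots,T\}$.

As time $t$ runs from $0$ to $1$, we extend $f$ to variables in $W$, which we call \emph{new}. If $g$ is the current partial labeling, the current weights and lengths are
\[
q(c):=\lambda\,e^{-\gamma(1+t)}\,(1-\eta)^{k(c)}\,p_g(c)^\alpha,\qquad\ell(c):=1+\sum_vQ^{j(v)}.
\]
Here $k(c)$ is the number of new variables in $\dom(c)$, the sum is over those variables, and $j(v)$ is the slot in which $v$ was labeled. Note that $\ell\le\ell^*$. We abbreviate $S_c:=S_c(q,\ell)$ and $S_c^+:=S_c^+(q,\ell)$.

At time $t_i$ we examine all variables $v\in W$ of color $i$ simultaneously, and test the following conditions:
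\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $\sum_{b\in C_v}S_b^+\le\eta/8$;
\item no variable of a constraint within distance $L$ of $C_v$ was labeled earlier in the current slot;
\item $S_c\le M^3$ for every $c$ within distance $M$ of $C_v$.
\end{enumerate}
Suppose $v$ passes all three tests in slot $j$. Let $q_a$ be the weights that would result from labeling $v$ alone by $a$. Then Lemma~\ref{lemma:step} applies with $C=C_v$ and $\Delta=Q^j$. Indeed, the assumption on $q_a$ follows from \eqref{eq:Jensen}, (a) holds by the choice of $M$, and (c) is (T1). By (T2), all lengths within distance $L$ of $C_v$ are at most $(d+1)Q^{j-1}$, which gives (b).

We label $v$ by $a$, where $(a,u)$ is the first pair in the sequence of color $i$ with $a\in E$ and $u\le1-Y^*(q_a)$. This label has law $\nu$. If there is no such pair, which has probability $0$, or if a test fails, then $v$ stays unlabeled. The process has finitely many steps, and its result $f'$ is Borel jointly in the variable and the random choices.

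Fix $c$. At each examination time, at most one examined variable lies in $\dom(B(c,M))$. So $S_c$ either stays the same or jumps by an increment $\xi_c$ as in Lemma~\ref{lemma:step}. Between examinations a monomial of degree $k$ decays at rate $\gamma k$, and hence
\begin{equation}\label{eq:decay}
\frac{d}{dt}S_c\,\le\,-\gamma L\,S_c^+.
\end{equation}
At time $0$ the function $e^\gamma q$ is admissible, so $S_c\le1/\gamma$ by Lemma~\ref{lemma:series}(iii).

\begin{claim}\label{claim:always}
For every outcome, $\lambda'p_{f'}^\alpha$ is admissible on all sets of at most $w$ constraints.
\end{claim}

By (T3), $S_c$ can increase only when it is at most $M^3$, and then by at most $KM(L+1)$. So $S_c\le M^3+KM(L+1)$ at all times. Every monomial of degree at most $4^wn$ has length at most $M$. By Lemma~\ref{lemma:detect} and \eqref{eq:M}, the function $e^{-\gamma}q$ at time $1$ is admissible on all sets of size at most $w$. It is at least $\lambda e^{-4\gamma}p_{f'}^\alpha=\lambda'p_{f'}^\alpha$, which proves the claim.

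\begin{claim}\label{claim:likely}
Each $v\in W$ stays unlabeled with probability at most $\delta$.
\end{claim}

Let $i$ be the color of $v$. We show that each test fails with probability at most $\delta/3$.

For (T1), consider the auxiliary process in which color $i$ is never examined. It is independent of $t_i$, and it agrees with the actual process until the examination at $t_i$. Conditionally on the times, each jump of $S_b$ in the auxiliary process has nonpositive mean given the past. Since $S_b\ge0$, \eqref{eq:decay} gives
\[
\gamma L\,\E\int_0^1S_b^+\,dt\ \le\ \frac1\gamma.
\]
As $t_i$ is uniform, the expected value of $S_b^+$ when $v$ is examined is at most $1/(\gamma^2L)$. By Markov's inequality, (T1) fails with probability at most $8(d+1)/(\eta\gamma^2L)\le\delta/3$.

Test (T2) concerns at most $(d+1)^{L+2}$ variables. Those in $W\setminus\{v\}$ have colors other than $i$, so each is examined in the same slot as $v$ with probability $1/T$. Thus (T2) fails with probability at most $\delta/3$.

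For (T3), condition on the times. By Lemma~\ref{lemma:step} and \eqref{eq:decay}, the values of $e^{\beta S_c}$ at time $0$ and just after each examination form a nonnegative supermartingale, and $S_c$ does not increase between examinations. By the maximal inequality, $S_c$ ever exceeds $M^3$ with probability at most $e^{-\beta(M^3-1/\gamma)}$. At most $(d+1)^{M+1}$ constraints lie within distance $M$ of $C_v$, so (T3) fails with probability at most $\delta/3$ by \eqref{eq:M}. This proves the claim.

\smallskip
By Claim~\ref{claim:likely} and Fubini's theorem, for some outcome the unlabeled part of $W$ has measure at most $\delta$. By Claim~\ref{claim:always}, this outcome has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}\label{subsec:final}

We now drop the bounds on the degrees and domains. Call a partial labeling $f$ \textbf{$(\lambda,\alpha)$-safe} if $\lambda p_f^\alpha$ is admissible.

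\begin{lemma}\label{lemma:extend}
Let $1\le\lambda'<\lambda$, $0<\alpha<\alpha'\le1$, $\delta>0$, and let $\mu$ be a Borel probability measure on $V$. Every Borel $(\lambda,\alpha)$-safe partial labeling $f$ has a Borel $(\lambda',\alpha')$-safe extension whose domain has measure at least $1-2\delta$.
\end{lemma}

\begin{proof}
Choose $R$ with $\alpha(1+1/R)\le\alpha'$. For $d\ge1$, let $A_d$ be the set of constraints with at most $d$ neighbors and at most $d$ variables. Let $W_d$ be the set of unlabeled variables $v$ such that $B(b,2R)\subseteq A_d$ for all $b\in C_v$. By local finiteness, the sets $W_d$ increase to the set of all unlabeled variables. Fix $d$ such that the unlabeled variables outside $W_d$ have measure at most $\delta$.

Apply Proposition~\ref{prop:most} to the CSP formed by the constraints in $A_d$, with $W=W_d$ and $w=(d+1)^R$. This gives a Borel extension $f'$ of $f$ whose domain has measure at least $1-2\delta$.

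Let $B$ be a ball of radius $R$ in $D$. If $\dom(B)$ contains no newly labeled variable, then $p_{f'}=p_f$ on $B$. Otherwise $B\subseteq A_d$ and $|B|\le w$. Either way, $\lambda'p_{f'}^\alpha$ is admissible on $B$. By Lemma~\ref{lemma:local}, $(\lambda'p_{f'}^\alpha)^{1+1/R}$ is admissible, and this function is at least $\lambda'p_{f'}^{\alpha'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
(i) By the Feldman--Moore theorem \cite{FM}, the components of $G$ are the orbits of a Borel action of a countable group. Let $\mu'$ be a convex combination, with positive coefficients, of all the translates of $\mu$. Then the union of the components that meet a $\mu'$-null Borel set is $\mu$-null.

Let $\lambda_n:=1+2^{-n}\epsilon$ and $\alpha_n:=1-2^{-n}\epsilon$. By \eqref{eq:hyp}, the empty labeling $f_0$ is $(\lambda_0,\alpha_0)$-safe. Lemma~\ref{lemma:extend} yields Borel partial labelings $f_0\subseteq f_1\subseteq\cdots$ such that $f_n$ is $(\lambda_n,\alpha_n)$-safe and its domain has $\mu'$-measure at least $1-2^{-n}$. Let $f:=\bigcup_nf_n$.

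If all variables of a constraint $c$ are labeled by $f$, then they are labeled by some $f_n$. Since $p_{f_n}(c)<1$, $f$ does not violate $c$. So $f$ is a Borel solution on the $\mu$-conull Borel set formed by the components that it labels entirely. On the remaining components, we replace $f$ by arbitrary solutions, which exist by Remark~\ref{remk:exists}. The result is a $\mu$-measurable solution to $\Pi$.

(ii) Conley, Jackson, Marks, Seward, and Tucker-Drob \cite[Thm.~4.8(b)]{CJMST} proved that every locally finite Borel graph on a Polish space has asymptotic separation index at most $1$ on some comeager Borel union of components. Apply this to $G$. Theorem~\ref{theo:Borel} gives a Borel solution on that comeager set, and Remark~\ref{remk:exists} extends it to a Baire measurable solution to $\Pi$.
\end{proof}

\end{document}
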